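# Finite generation of the algebra of conformal blocks in all types, and a singular curve where it fails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Moon and Yoo that the algebra of conformal blocks is finitely generated for every simple Lie algebra and every stable pointed curve. We also show that it is Gorenstein with rational singularities. Consequently, for every simple simply connected group $G$, the moduli spaces of semistable $G$-bundles extend to a flat family of klt Fano varieties over $\overline{\mathcal M}_g$. Belkale and Gibney asked whether finite generation holds on all singular curves. We prove that it holds on seminormal curves, and that it fails for every $\mathrm{SL}_r$ on an integral curve of arithmetic genus 15.

## 1. Introduction

We work over $\mathbb C$. Let $G$ be simple and simply connected, with Lie algebra $\mathfrak g$, Borel subgroup $B=TU$ and weight lattice $\Lambda$. Let $\theta$ be the highest root, $\rho$ half the sum of the positive roots, and $h$ the dual Coxeter number. We normalize the invariant form by $(\theta,\theta)=2$ and use it to identify the Cartan subalgebra with its dual.

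A *pointed curve* $X=(C;p_1,\dots,p_n)$ is a connected reduced projective curve with $n\ge0$ distinct smooth points. Let $\mathrm{Par}(X)$ be the stack of $G$-bundles on $C$ with a $B$-reduction (a *flag*) at each $p_i$.

For smooth $C$, let $\mathcal L$ be the positive generator of $\mathrm{Pic}\,\mathrm{Bun}_G(C)$. For general $C$, let $\mathcal L$ be the product of the pullbacks of these generators from the components of the normalization. For $G=\mathrm{SL}_r$ this is the determinant of cohomology $\mathcal D(E)=\det R\Gamma(C,E)^{-1}$.

For $\lambda\in\Lambda^n$, let $\mathcal L(\ell,\lambda)$ be $\mathcal L^{\ell}$ tensored with the line bundles associated with the flags and the characters $-\lambda_i$. Put
$$A(X)=\bigoplus_{(\ell,\lambda)\in\mathbb Z\times\Lambda^n}H^0\big(\mathrm{Par}(X),\mathcal L(\ell,\lambda)\big).$$
The integer $\ell$ is the *level*. For stable $X$, this ring is the algebra of conformal blocks. It is then the fibre at $X$ of a sheaf of algebras $\mathcal A$ on $\overline{\mathcal M}_{g,n}$.

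### The problems and previous results

Moon and Yoo conjectured that $A(X)$ is finitely generated for all $G$ and all stable $X$ [MY, Conjecture 1.4]. Belkale and Gibney had raised the same question. They also asked whether finite generation for $\mathrm{SL}_r$ holds on *all* singular curves [BG, end of §1].

Finite generation on stable curves was known in the following cases:

- type A with $n=0$, by Belkale–Gibney [BG];
- type A with any $n$, by Moon–Yoo [MY];
- types A and C with $n=0$, by Wilson [W];
- all classical types, by Zhang–Zhou [ZZ] in March 2026.

For these groups, the same papers construct flat degenerations of moduli spaces of bundles with irreducible normal fibres.

Moon and Yoo also list the Gorenstein property as open [MY, §1.4]. They record that Manon proved it for $\mathrm{SL}_2$ and $\mathrm{SL}_3$ on general smooth curves. For recent work on the three-point algebra in type A, see Fei [Fe].

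### Results

A curve is *seminormal* if each singularity is analytically a union of coordinate axes. Nodal curves are seminormal.

**Theorem A.** *For every $G$ and every seminormal pointed curve $X$, the algebra $A(X)$ is a finitely generated normal domain with rational singularities. If $X$ is smooth or stable, then $A(X)$ is Gorenstein.*

**Theorem B.** *Let $G$ be arbitrary and $2g-2+n>0$.*

1. *The sheaf of algebras $\mathcal A$ on $\overline{\mathcal M}_{g,n}$ is of finite type.*
2. *For $\ell>0$ and any $\lambda$, the family $\operatorname{Proj}\bigoplus_{k\ge0}\mathcal A_{k\ell,k\lambda}$ is flat and projective over $\overline{\mathcal M}_{g,n}$. Its nonempty fibres are normal varieties of globally $F$-regular type.*
3. *Let $n=0$. Every fibre of $\operatorname{Proj}\mathcal A\to\overline{\mathcal M}_g$ is a klt Fano variety with canonical sheaf $\mathcal O(-2h)$. The fibre over a smooth curve is the moduli space of semistable $G$-bundles.*

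Here *Fano* means that $-K$ is $\mathbb Q$-Cartier and ample.

**Theorem C.** *There is an integral projective curve $C$ of arithmetic genus 15, with one singular point, such that for every $r\ge2$ the ring*
$$\bigoplus_{\ell\ge0}H^0(\mathrm{Bun}_{\mathrm{SL}_r}(C),\mathcal D^{\ell})$$
*is not finitely generated.*

Theorem A settles the Moon–Yoo conjecture, whose open cases were $G_2,F_4,E_6,E_7,E_8$. It also settles their Gorenstein problem. Theorem C answers the question of Belkale and Gibney on singular curves. To my knowledge, the seminormal case and the statements about singularities and the Fano property over all of the boundary are new even in type A.

### Method

We use the idea of Sun and Zhou [SZ]: add flags at auxiliary points until the moduli space with anticanonical weights is Fano, and then descend along the flag bundle. Finite generation is obtained from the Fano property as in [MY, ZZ].

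Lemma 3.2 gives the required ampleness by one computation valid in all types. We then descend rational singularities together with finite generation. Theorem C is proved by mapping the section ring onto a ring of Nagata type.

## 2. Results used

### Bundles and conformal blocks

**(B1)** [LS; Ku, Chapter 8]. Let $C$ be smooth of genus $g$. Then $\mathrm{Par}(X)$ is smooth and irreducible of dimension $(g-1)\dim G+n\dim G/B$. The bundles $\mathcal L(\ell,\lambda)$ identify its Picard group with $\mathbb Z\times\Lambda^n$. Their spaces of sections are finite-dimensional. They vanish unless $\ell\ge0$ and each $\lambda_i$ is dominant with $(\lambda_i,\theta)\le\ell$.

For a representation $V$, define $d_V$ by $\operatorname{tr}_V(xy)=d_V(x,y)$. Then $\mathcal D(E(V))\cong\mathcal L^{d_V}$. Since $d_{\mathfrak g}=2h$, the anticanonical bundle of $\mathrm{Par}(X)$ is $\mathcal L(2h;2\rho,\dots,2\rho)$.

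**(B2)** [TUY; BF, Theorem 1.7; Ma, §2]. Conformal blocks form vector bundles $\mathcal A_{\ell,\lambda}$ of finite rank on $\overline{\mathcal M}_{g,n}$, compatible with base change. The fibre of $\mathcal A=\bigoplus\mathcal A_{\ell,\lambda}$ at $X$ is the algebra $A(X)$.

On a small affine étale chart $S$, add sections of weight zero so that every component of every fibre is marked, and choose formal coordinates. Then
$$\mathcal A_{\ell,\lambda}(S)\subset\operatorname{Hom}_{\mathbb C}(\mathcal H_{\ell,\lambda},\mathcal O(S)),$$
and the corresponding map on each fibre is injective. Here $\mathcal H_{\ell,\lambda}$ is the tensor product of the integrable highest weight modules at the marked points. Multiplication is dual to the Cartan embeddings $\mathcal H_{\ell+\ell',\lambda+\lambda'}\to\mathcal H_{\ell,\lambda}\otimes\mathcal H_{\ell',\lambda'}$.

**(B3)** [TW, §2; Ku, Theorems 6.1.15, 6.1.17 and Chapter 7]; see also the summary in [ZZ, §2.1]. Let $C$ be smooth, with either $n\ge5$, or $n=0$ and $g\ge2$. Give every marked point a rational weight $\tau$ with $0<(\alpha,\tau)<1$ for all positive roots $\alpha$.

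Let $E_P$ be a reduction to a standard maximal parabolic subgroup $P$, with fundamental weight $\omega_P$. It has *position* $w_i$ at $p_i$ if, in a frame of $E_P$, the flag lies in $Pw_i^{-1}B/B$. A parabolic bundle is *semistable* if all such reductions satisfy
$$\deg E_P(\omega_P)+\sum_i(w_i\omega_P,\tau)\le0,\tag{1}$$
and *stable* if all these inequalities are strict. Both conditions are open.

If the semistable substack is nonempty, it is $[Y/H]$ with $Y$ a smooth variety and $H$ reductive. There is a good quotient $M=Y/\!/H$, which is a normal projective variety. Stable points have closed orbits and finite stabilizers.

The construction uses a Galois cover $\pi:\widehat C\to C$, ramified exactly over the $p_i$, with index $m$ such that $m\tau$ is a cocharacter. If $n=0$, take $\widehat C=C$. A parabolic bundle $E$ corresponds to an equivariant bundle $\widehat E$ on $\widehat C$.

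For a representation $V=\bigoplus V_\mu$, the bundle $\widehat E(V)$ equals $\pi^*E(V)$ away from the ramification points. At a ramification point with coordinate $z$, its completed stalk is
$$\bigoplus_\mu z^{-m(\mu,\tau)}V_\mu[[z]],\tag{2}$$
in a formal trivialization of $E$ taking the flag to $B$.

If $V$ is faithful, then $E\mapsto\widehat E(V)$ induces a finite morphism from $M$ to the moduli space of semistable vector bundles with trivial determinant on $\widehat C$. On the latter space, $\mathcal D$ descends to an ample line bundle [DN].

### General results

**(G1)** Let a reductive group act on a normal affine variety. If the variety has rational singularities, so does the quotient [Bo]. If the variety is klt and the quotient is $\mathbb Q$-Gorenstein, then the quotient is klt [BGLM, Theorem 1].

**(G2)** Let $M$ be a klt Fano variety whose class group is free of finite rank. Its Cox ring $R$ is finitely generated [BCHM, Corollary 1.3.2] and log terminal [GOST, Theorem 1.1]. Both results are applied to a small $\mathbb Q$-factorialization, which is of Fano type and has the same Cox ring. Moreover, $R$ is factorial [EKW], and its graded canonical module is $R(K_M)$ [HK].

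**(G3)** Let a connected reductive group with maximal unipotent subgroup $U'$ act rationally on a $\mathbb C$-domain $R$. If $R^{U'}$ is finitely generated and normal with rational singularities, then so is $R$ [Po; Ti, Theorem D.5].

**(G4)** Let $R=\bigoplus_{\ell\ge0}R_\ell$ be a finitely generated Cohen–Macaulay domain with $R_0=\mathbb C$ and Hilbert series $H_R$. Then $\omega_R\cong R(a)$ if and only if $H_R(t^{-1})=(-1)^{\dim R}t^{-a}H_R(t)$ [St, Theorem 4.4].

**(G5)** Let $O$ be a noetherian domain, and let $R\subset R'$ be finitely generated $O$-algebras. Then $R'/R$ becomes free after inverting one nonzero element of $O$ [HR, Lemma 8.1].

## 3. Smooth curves

Let $C$ be smooth and take $\tau=\rho/h$. Every positive root $\alpha$ satisfies
$$\frac1{3h}\le(\alpha,\tau)\le1-\frac1h.\tag{3}$$
Until Corollary 3.4, we assume that
$$n\ge9h,\qquad\text{or}\qquad n=0,\quad g\ge2,\quad(g,G)\ne(2,\mathrm{SL}_2).\tag{$*$}$$

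Let $\mathcal U\subset\mathrm{Par}(X)$ be the locus of stable objects whose automorphism group is the centre $Z(G)$. It is open by Luna's slice theorem. The next lemma is a dimension count of a standard kind; compare [ZZ, §2.2].

**Lemma 3.1.** *The complement of $\mathcal U$ has codimension at least two.*

*Proof.* First consider objects that are not stable. Fix a standard maximal parabolic $P$. Let $\Phi_P$ be the set of roots of its unipotent radical. Their sum $\chi$ is a positive multiple of $\omega_P$.

The stack of $P$-bundles with $\deg E_P(\chi)=d$ has dimension $(g-1)\dim P-d$. The orbit $Pw^{-1}B/B$ has codimension $\#\{\alpha\in\Phi_P:w\alpha>0\}$ in $G/B$. So the objects having a reduction of degree $d$ and positions $w_i$ form a locus of codimension at least
$$(g-1)|\Phi_P|+d+\sum_i\#\{\alpha\in\Phi_P:w_i\alpha>0\}.$$
If the reduction violates stability, then $d\ge-\sum_i(w_i\chi,\tau)$ by (1). By (3), the codimension is then at least
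$$(g-1)|\Phi_P|+\sum_i\sum_{\alpha\in\Phi_P}\big(\mathbf 1_{w_i\alpha>0}-(w_i\alpha,\tau)\big)\ \ge\ |\Phi_P|\Big(g-1+\frac n{3h}\Big).$$
This is at least two under $(*)$, since $|\Phi_P|\ge2$ unless $G=\mathrm{SL}_2$.

Now let a stable object have a noncentral automorphism. The automorphism has finite order, so its values lie in the conjugacy class of a single noncentral element $s\in T$ of finite order. It reduces the bundle to the centralizer $G_s$. This group is connected and reductive, of dimension $\dim G-2\delta$ with $\delta\ge1$.

Each flag lies in $(G/B)^s$. This is a finite union of flag varieties of $G_s$, and has codimension $\delta$ in $G/B$. Such objects therefore form a locus of codimension at least $(2g-2+n)\delta\ge2$.

There are only countably many choices of $(P,d,w_i)$ and of $s$, so the lemma follows. ∎

**Lemma 3.2.** *A positive power of the anticanonical bundle of the semistable stack descends to an ample line bundle on $M$.*

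*Proof.* We compute the determinant bundle of the cover, as Biswas and Raghavendra did for parabolic vector bundles; compare also [Te, §9].

Let $F$ be a family of vector bundles on $C$ with trivial determinant, and let $N$ be a fixed vector bundle. Then
$$\mathcal D(F\otimes N)\cong\mathcal D(F)^{\operatorname{rk}N}.\tag{4}$$
Indeed, $N$ has a filtration with line bundle quotients, and twisting by a point $x$ changes $\mathcal D$ by the trivial line bundle $\det F_x$.

Fix a faithful representation $V$, and put $k=d_V\deg\pi$. Applying (4) with $N=\pi_*\mathcal O_{\widehat C}$ gives $\mathcal D(\pi^*E(V))\cong\mathcal L^k$.

Consider a ramification point over $p_i$. The trivializations allowed in (2) form a torsor under the Iwahori group. This group preserves both the lattice (2) and $V[[z]]$, and its characters are determined on $T$. Comparing both lattices with $z^jV[[z]]$ for large $j$, we see that their relative determinant has character
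$$\sum_\mu(\dim V_\mu)\,m(\mu,\tau)\,\mu=m\,d_V\,\tau .$$
So the modification (2) tensors $\det R\Gamma$ with the line bundle associated with the $i$-th flag and the character $md_V\tau$.

There are $(\deg\pi)/m$ points over each $p_i$. Taking inverses, we obtain
$$\mathcal D(\widehat E(V))\cong\mathcal L(k;k\tau,\dots,k\tau).$$
The left side descends to an ample line bundle on $M$, by the finite morphism in (B3). Since $\tau=\rho/h$, its $2h$-th power is the $k$-th power of the anticanonical bundle. ∎

**Proposition 3.3.** *Under $(*)$, the variety $M$ is klt Fano, its class group is free of finite rank, and $A(X)=\operatorname{Cox}(M)$.*

*Proof.* By Luna's slice theorem, $\mathcal U$ is the preimage of a smooth open set $M^\circ\subset M$, and $\mathcal U\to M^\circ$ is a $Z(G)$-gerbe.

The complement of $M^\circ$ contains no prime divisor. Otherwise, take a local equation of such a divisor at a smooth point of $M$. Since $Y\to M$ is surjective, its pullback would vanish on a divisor of $Y$ lying outside $\mathcal U$. This contradicts Lemma 3.1.

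Hence $\mathrm{Cl}(M)=\mathrm{Pic}(M^\circ)$. This is the subgroup of
$$\mathrm{Pic}(\mathcal U)=\mathrm{Pic}(\mathrm{Par}(X))=\mathbb Z\times\Lambda^n$$
consisting of the line bundles on which $Z(G)$ acts trivially. The other line bundles have no nonzero sections. Sections extend across codimension two on both $M$ and $\mathrm{Par}(X)$. Therefore $A(X)=\operatorname{Cox}(M)$.

The gerbe is étale, so $K_{M^\circ}$ pulls back to the canonical bundle of $\mathcal U$. By Lemma 3.2, $-K_M$ is $\mathbb Q$-Cartier and ample. Finally, $M$ is locally a reductive quotient of a smooth affine variety, so it is klt by (G1). ∎

**Corollary 3.4.** *For every smooth pointed curve $X$, stable or not, $A(X)$ is a finitely generated factorial Gorenstein domain with rational singularities.*

*Proof.* Add $j$ points to get a pointed curve $X'$ with at least $9h$ points. By Proposition 3.3 and (G2), $A(X')$ is finitely generated and factorial, with rational singularities.

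The map $\mathrm{Par}(X')\to\mathrm{Par}(X)$ is a $(G/B)^j$-bundle. So $A(X)$ is the part of $A(X')$ with weight zero at the new points, that is, $A(X)=A(X')^{T^j}$. It is finitely generated, and it has rational singularities by (G1).

Grade $A(X')$ by the sum of $\langle\lambda_i,2\rho^\vee\rangle$ over the new points. Only dominant weights occur, so this grading is nonnegative and its degree zero part is $A(X)$. Every factor of a nonzero element of $A(X)$ therefore lies in $A(X)$. Hence $A(X)$ is factorial. A finitely generated factorial Cohen–Macaulay algebra is Gorenstein. ∎

## 4. Proof of Theorem A

This step uses the contraction to $U$-invariants that underlies Manon's degenerations [Ma].

Let $X$ be seminormal. Let $\Sigma$ be the preimage of the singular set in the normalization $\widetilde C$. Let $X_v$ be the components of $\widetilde C$, each marked by the points $p_i$ and the points of $\Sigma$ that lie on it.

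Let $\mathcal F$ be the stack of $G$-bundles on $\widetilde C$ with flags at the $p_i$ and trivializations of the fibres over $\Sigma$. It is smooth and irreducible, and $G^\Sigma$ acts on it. Consider the domain
$$R=\bigoplus_{\ell,\lambda}H^0(\mathcal F,\mathcal L(\ell,\lambda)).$$

Each $\mathrm{Par}(X_v)$ has an open substack of finite type whose complement has codimension at least two: add points and take the image of $\mathcal U$. All sections may be computed over these substacks. Thus the Künneth formula applies, sections commute with direct sums, and the action of $G^\Sigma$ on $R$ is rational.

The stack $[\mathcal F/U^\Sigma]$ is a $T^\Sigma$-torsor over $\prod_v\mathrm{Par}(X_v)$. Decomposing by characters identifies $R^{U^\Sigma}$ with the subalgebra of $\bigotimes_vA(X_v)$ in which all levels are equal. This is the ring of invariants of the torus $\{(t_v):\prod t_v=1\}$, acting through the levels.

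By Corollary 3.4 and (G1), $R^{U^\Sigma}$ is finitely generated and normal with rational singularities. By (G3), so is $R$.

Since $C$ is seminormal, a bundle on $C$ is a bundle on $\widetilde C$ together with an identification of the fibres over each singular point. Thus
$$\mathrm{Par}(X)=[\mathcal F/G^{\operatorname{Sing}C}],$$
where $G^{\operatorname{Sing}C}$ is embedded diagonally in $G^\Sigma$. So $A(X)$ is the ring of invariants of a reductive group acting on $R$. It is therefore a finitely generated normal domain, and it has rational singularities by (G1).

It remains to prove the Gorenstein property for stable $X$. Grade $A(X)$ by level. It is a Cohen–Macaulay domain with $A(X)_0=\mathbb C$. By (B2), it has the same Hilbert series as $A(X')$ for a smooth $X'\in\mathcal M_{g,n}$. The latter ring is Gorenstein by Corollary 3.4. By (G4), $A(X)$ is Gorenstein, and its canonical module has the same degree shift. ∎

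## 5. Proof of Theorem B

### Part (1)

We need a bound on the levels of generators that is uniform in $X$. Work on one of finitely many affine charts as in (B2). Let $S=\operatorname{Spec}O$ be an integral closed subscheme of that chart, and write $\mathcal A_S$ for the corresponding $O$-algebra.

*Claim. The algebra $\mathcal A_S$ is finitely generated over a dense open subset of $S$.*

Fix a closed point $s\in S$, with fibre $\mathcal A_s$. Let $x=(x_1,\dots,x_k)$ be a word in the Chevalley lowering operators of the affine Lie algebras at the marked points. These operators act locally nilpotently on $\mathcal H_{\ell,\lambda}$. Let $v_{\ell,\lambda}$ be the highest weight vector. Define
$$\psi_x:\mathcal A_S\to O[t_1,\dots,t_k][\mathbb Z\times\Lambda^n],\qquad
\varphi\mapsto\varphi\big(e^{t_1x_1}\cdots e^{t_kx_k}v_{\ell,\lambda}\big)\,[\ell,\lambda]$$
for $\varphi$ of degree $(\ell,\lambda)$. This is an algebra homomorphism. Indeed, the Cartan embedding sends the highest weight vector to the tensor product of highest weight vectors, and the exponentials act diagonally.

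On $\mathcal A_s$, the kernels of the maps $\psi_x$ are prime ideals. Their intersection is zero, because the vectors $x_1\cdots x_kv_{\ell,\lambda}$ span $\mathcal H_{\ell,\lambda}$. The kernel for a concatenation of two words is contained in the kernels for both words.

By Theorem A, $\mathcal A_s$ has finite Krull dimension. So this family of primes has a minimal member, and that member must be zero. Fix a word $x$ with zero kernel. The graded pieces of $\mathcal A_S$ are finite projective modules over the domain $O$, so injectivity at $s$ implies that $\psi_x$ is injective.

Choose $d$ such that $\mathcal A_s$ is generated in levels at most $d$. Let $\mathcal B\subset\mathcal A_S$ be the subalgebra generated in those levels. By Nakayama's lemma in each degree, $\mathcal A_S/\mathcal B$ is a torsion $O$-module. It embeds in
$$O[t_1,\dots,t_k][\mathbb Z\times\Lambda^n]\,/\,\psi_x(\mathcal B).$$
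By (G5), this module is free over a dense open subset of $S$. Over that subset $\mathcal A_S=\mathcal B$, which proves the claim.

By noetherian induction, there is one $d$ such that every closed fibre of $\mathcal A$ is generated in levels at most $d$. By Nakayama's lemma in each degree, so is $\mathcal A$.

### Part (2)

The algebra $\bigoplus_k\mathcal A_{k\ell,k\lambda}$ is the ring of invariants of a diagonalizable group acting on $\mathcal A$, so it is of finite type. Its graded pieces are locally free. Hence its Proj is flat and projective.

By Theorem A, $A(X)$ is Gorenstein with rational singularities, and hence log terminal. So its general reductions modulo $p$ are strongly $F$-regular [Ha]. Choose a multigraded model for these reductions.

For sufficiently divisible $j$, the subring $\bigoplus_kA(X)_{kj\ell,kj\lambda}$ is normal and generated in degree $k=1$. If the fibre is nonempty, this subring is the section ring of an ample line bundle on it. It is a direct summand of $A(X)$, and remains so after reduction.

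Direct summands of strongly $F$-regular rings are strongly $F$-regular. A projective variety with a strongly $F$-regular section ring is globally $F$-regular [Sm, Theorem 3.10]. This proves (2).

### Part (3)

Let $R=A(C)$. We first prove two statements:

- (a) $\omega_R\cong R(-2h)$.
- (b) Every root of unity $\zeta\ne1$, acting through the grading, has fixed locus of codimension at least two in $\operatorname{Spec}R$.

*Smooth curves.* If $(g,G)=(2,\mathrm{SL}_2)$, then $M=\mathbb P^3$ and $R$ is a polynomial ring in four variables of level one [NR, BL]. Both statements hold.

Otherwise Proposition 3.3 applies. The centre acts trivially on $\mathcal L$: this can be checked at the trivial bundle, whose automorphism group $G$ has no nontrivial characters. Thus $\mathrm{Cl}(M)=\mathbb Z\mathcal L$ and $\operatorname{Proj}R=M$. Statement (a) follows from (G2).

Suppose (b) fails. Since $R$ is factorial, all $R_\ell$ with $\zeta^\ell\ne1$ then have a common homogeneous factor of positive degree. The corresponding linear systems on $M$ have a fixed divisor. This is impossible, because by Serre's theorem the reflexive sheaves of class $\ell\mathcal L$ are globally generated for all large $\ell$.

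*Stable curves.* Statement (a) follows from the last paragraph of Section 4.

Suppose $\zeta$ fixes a subvariety of codimension at most one in $\operatorname{Spec}R$. A general point $z$ of this subvariety is a smooth point of $\operatorname{Spec}R$, by normality. By flatness and (1), the morphism $\operatorname{Spec}\mathcal A\to\overline{\mathcal M}_g$ is smooth at $z$.

In characteristic zero, the fixed locus of a finite group acting on a smooth scheme over a base is smooth over that base. So the fixed locus of $\zeta$ has codimension at most one in all nearby fibres. These include fibres over smooth curves, which is a contradiction. This proves (b).

*Conclusion.* Only finitely many elements of $\mathbb G_m$ fix a point other than the vertex. By (b), the action is therefore free outside codimension two. So the sheaves $\mathcal O(j)$ on $\operatorname{Proj}R$ are the reflexive powers of $\mathcal O(1)$. By (a), the canonical sheaf is $\mathcal O(-2h)$. Thus $-K$ is $\mathbb Q$-Cartier and ample.

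The standard affine charts of $\operatorname{Proj}R$ are $\mathbb G_m$-quotients of open subsets of the klt variety $\operatorname{Spec}R$. They are klt by (G1). ∎

## 6. Proof of Theorem C

In this section $G=\mathrm{SL}_r$. Let $e=E_{12}$ and $e'=E_{21}$ be elementary matrices, so that $\operatorname{tr}(ee')=1$.

### 6.1. A ring of Nagata type

Let $\Gamma=\{c=0\}$ be a smooth plane cubic. Choose $v_1,\dots,v_9\in\mathbb C^3$ representing distinct points of $\Gamma$, such that $\mathcal O_\Gamma(3)(-\sum[v_i])$ is not torsion.

Let $N_\ell$ be the space of polynomials $f$ on $\mathbb C^3$ with $\partial_{v_i}^{\ell+1}f=0$ for all $i$. Then $N=\bigoplus_{\ell\ge0}N_\ell$ is an algebra, bigraded by $\ell$ and by the polynomial degree $d$. A form of degree $d$ lies in $N_\ell$ exactly when it has multiplicity at least $d-\ell$ at each $[v_i]$.

The next lemma is the classical nine-point form of Nagata's construction, used for instance by Steinberg. We include a proof.

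**Lemma 6.1.** *Every element of $N_\ell$ has degree at most $3\ell/2$. The algebra $N$ is not finitely generated.*

*Proof.* Let $f\in N_\ell$ be a nonzero form of degree $d$. Put $m=d-\ell$ and $k=d-3m=3\ell-2d$.

Suppose $m>0$ and $k\le0$. The line bundle $\mathcal O_\Gamma(d)(-m\sum[v_i])$ is nontrivial of degree $3k\le0$, so it has no nonzero sections. Hence $c$ divides $f$. Dividing by $c$ replaces $(d,m)$ by $(d-3,m-1)$ and preserves $k$. Repeating this shows that $k=0$ and $f\in\mathbb Cc^m$.

If $m\le0$, then $k\ge0$, with equality only when $d=m=0$.

So $k$ defines a nonnegative grading of $N$, which gives the degree bound. The part with $k=0$ is $\mathbb C[c]$, with $c$ in level two.

If $N$ were finitely generated, the part with $k=1$ would be a finite $\mathbb C[c]$-module. Its graded pieces would then have bounded dimension. But the piece with $d=3m+1$ has dimension at least
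$$\binom{3m+3}2-9\binom{m+1}2=3(m+1).\qquad∎$$

### 6.2. The curve

Choose distinct points $q_1,\dots,q_{11}\in\mathbb A^1\subset\mathbb P^1$. Let $z$ be the coordinate on $\mathbb A^1$. Put $t_i=z-q_i$ and $D=2\sum q_i$, so that $\mathcal O_D=\prod_i\mathbb C[t_i]/(t_i^2)$. We regard $t_i$ as an element of $\mathcal O_D$ supported in the $i$-th factor.

Let
$$W=\Big\{\sum_{i=1}^9w_it_i:\ \sum_{i=1}^9w_iv_i=0\Big\},\qquad O_0=\mathbb C\cdot1\oplus W\subset\mathcal O_D .$$
Then $O_0$ is a local subalgebra of dimension 7.

Let $C$ be obtained from $\mathbb P^1$ by pinching $D$ to $\operatorname{Spec}O_0$. Its functions near the singular point are the functions regular at all $q_i$ whose restriction to $D$ lies in $O_0$. The curve is integral and projective, has one singular point, and has arithmetic genus $22-7=15$.

We will construct a surjective algebra homomorphism $A(C)\to N$. By Lemma 6.1, this proves Theorem C.

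Let $\mathcal F$ now be the smooth stack of $\mathrm{SL}_r$-bundles $E$ on $\mathbb P^1$ with a trivialization $\phi:E|_D\to\mathcal O_D^r$ of determinant one. The group $G(\mathcal O_D)$ acts by changing $\phi$. Patching of vector bundles gives
$$\mathrm{Bun}_G(C)=[\mathcal F/K],\qquad K=G(O_0)=G\ltimes(\mathfrak g\otimes W).$$
The determinants of cohomology on $C$ and on $\mathbb P^1$ differ by a power of the determinant of the fibre at the singular point, which is trivial. Hence
$$A(C)_\ell=H^0(\mathcal F,\mathcal D^\ell)^K .$$

Fix a basis of the fibre of $\mathcal D$ at the trivial bundle. A section $s\in H^0(\mathcal F,\mathcal D^\ell)$ then gives a regular function $\hat s(\gamma)=s(\mathcal O^r,\gamma)$ on $G(\mathcal O_D)$. It also gives a polynomial on $\mathfrak g^{11}$,
$$s^\flat(Z_1,\dots,Z_{11})=\hat s\Big(1+\sum t_iZ_i\Big).$$

If $s$ is $K$-invariant, then $s^\flat$ is invariant under translation by $\mathfrak g\otimes W$. It is also invariant under simultaneous conjugation, because $G=\operatorname{Aut}(\mathcal O^r)$ acts trivially on the fibre of $\mathcal D$.

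By the translation invariance, the formula
$$\Psi(s)\Big(\sum_{i=1}^9u_iv_i\Big)=s^\flat(u_1e,\dots,u_9e,e',e')$$
defines a polynomial $\Psi(s)$ on $\mathbb C^3$ for each $s\in A(C)_\ell$. The map $\Psi$ is multiplicative. We will show that $\Psi(A(C)_\ell)=N_\ell$.

### 6.3. The image lies in $N_\ell$

**Lemma 6.2.** *For $s\in H^0(\mathcal F,\mathcal D^\ell)$, the polynomial $s^\flat(Z_1,\dots,Z_i+ae,\dots,Z_{11})$ has degree at most $\ell$ in $a$.*

*Proof.* We use a line of Hecke modifications. Take $x\in\mathbb A^1\setminus D$, and put
$$g_a=1+\frac{ae}{z-x},\qquad E_a=g_a(\mathcal O^r).$$
The sheaf $E_a$ equals $\mathcal O^r$ away from $x$. At $x$, in the standard basis $b_1,\dots,b_r$, it lies between the lattices
$$E_-=\langle b_1,(z-x)b_2,b_3,\dots\rangle,\qquad E_+=\langle (z-x)^{-1}b_1,b_2,b_3,\dots\rangle .$$
It corresponds to the line spanned by $b_2+a(z-x)^{-1}b_1$ in $E_+/E_-\cong\mathbb C^2$.

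Allowing all lines in $E_+/E_-$ extends the $E_a$ to a family of $\mathrm{SL}_r$-bundles parametrized by $\mathbb P^1$. Its quotient by the constant family $E_-$ is $\mathcal O(-1)$, supported at $x$. So $\mathcal D$ has degree one on this $\mathbb P^1$.

Give the family a constant trivialization $\gamma\in G(\mathcal O_D)$ along $D$. For $a\in\mathbb A^1$, the matrix $g_a$ identifies $(\mathcal O^r,\gamma\, g_a|_D)$ with $(E_a,\gamma)$. A section of $\mathcal O_{\mathbb P^1}(\ell)$ has degree at most $\ell$ in any trivialization over $\mathbb A^1$. Hence
$$\deg_a\hat s\big(\gamma(1+a\xi e)\big)\le\ell\tag{5}$$
for $\xi=(z-x)^{-1}|_D$.

Condition (5) is closed in $\xi\in\mathcal O_D$ and is preserved by scaling $\xi$. As $x\to q_i$, we have
$$-(x-q_i)^2\,(z-x)^{-1}|_D\longrightarrow t_i .$$
So (5) holds for $\xi=t_i$. Taking $\gamma=1+\sum t_jZ_j$ proves the lemma. ∎

It follows that $\Psi(A(C)_\ell)\subset N_\ell$.

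### 6.4. Construction of sections

Let $J=G\ltimes\mathfrak g^{11}\subset G(\mathcal O_D)$ be the subgroup generated by the constant matrices and the elements $1+\sum t_iZ_i$. It contains $K$. It acts on $\mathfrak g^{11}$ by simultaneous conjugation and by translations.

Let $Q_\ell$ be the $J$-module of polynomials on $\mathfrak g^{11}$ of degree at most $\ell$ in each of the eleven arguments.

**Lemma 6.3.** *For $\ell\ge1$ there is a $J$-equivariant linear map $\sigma_\ell:Q_\ell\to H^0(\mathcal F,\mathcal D^\ell)$ such that*
$$\sigma_\ell(P)^\flat=P+(\text{terms of smaller total degree}).$$

*Proof.* We first treat $\ell=1$, in three steps.

*Step 1: sections from exterior forms.* Let $\mathcal N=\mathcal O_{\mathbb P^1}(\sum q_i-\infty)$, trivialized near $q_i$ by $(z-q_i)^{-1}$. Put $V_i=\mathbb C^r\oplus t_i\mathbb C^r$. Restriction to $D$ followed by $\phi$ gives a map
$$H^0(E\otimes\mathcal N)\longrightarrow\mathcal O_D^r=\bigoplus_iV_i .\tag{6}$$

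On the open substack where $H^1(E\otimes\mathcal N)=0$, the source is a vector bundle of rank $11r$. By (4), its determinant is $\mathcal D^{-1}$. So an alternating $11r$-form on $\bigoplus V_i$ pulls back to a section of $\mathcal D$ on this substack.

The substack contains the splitting types $\mathcal O^r$ and $\mathcal O(1)\oplus\mathcal O^{r-2}\oplus\mathcal O(-1)$. Every other type has codimension $h^1(\operatorname{End}E)\ge2$. The section therefore extends to $\mathcal F$. We obtain a $G(\mathcal O_D)$-equivariant map
$$\textstyle\bigwedge^{11r}\big(\bigoplus_iV_i\big)^*\longrightarrow H^0(\mathcal F,\mathcal D).\tag{7}$$

*Step 2: exterior forms from polynomials.* Write elements of $\mathbb C^r\oplus t\mathbb C^r$ as $y+ty'$. For $Y\in\mathfrak g$, define
$$\eta=dy_1\wedge\dots\wedge dy_r,\qquad
\eta_Y=\sum_{a=1}^r dy_1\wedge\dots\wedge(Y\,dy')_a\wedge\dots\wedge dy_r ,$$
where $(Y\,dy')_a$ replaces the factor $dy_a$.

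Pullback by $1+tZ$ fixes $\eta$ and sends $\eta_Y$ to $\eta_Y+\operatorname{tr}(YZ)\eta$. Pullback by $g\in G$ fixes $\eta$ and sends $\eta_Y$ to $\eta_{g^{-1}Yg}$. So the map from affine functions on $\mathfrak g$ to $r$-forms,
$$\big(Z\mapsto b+\operatorname{tr}(YZ)\big)\ \longmapsto\ b\,\eta+\eta_Y ,$$
is equivariant for translations and conjugation.

The space $Q_1$ is the tensor product of eleven copies of the space of affine functions. Taking the wedge product over $i$ and applying (7) defines a $J$-equivariant map $\sigma_1$.

*Step 3: the leading term.* For $E=\mathcal O^r$, the sections of $E\otimes\mathcal N$ are $\sum_jy^{(j)}/(z-q_j)$ with $y^{(j)}\in\mathbb C^r$. For $\phi=1+\sum t_iZ_i$, the $i$-th component of (6) is
$$y^{(i)}+t_i\Big(Z_iy^{(i)}+\sum_{j\ne i}\frac{y^{(j)}}{q_i-q_j}\Big).$$
So $\eta$ on $V_i$ pulls back to the volume form $\eta^{(i)}$ in the variables $y^{(i)}$. The form $\eta_Y$ on $V_i$ pulls back to $\operatorname{tr}(YZ_i)\eta^{(i)}$ plus a form independent of $Z$. Rescale $\sigma_1$ so that $\sigma_1(1)^\flat=1$. Then $\sigma_1(P)^\flat$ equals $P$ plus terms of smaller degree.

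*General $\ell$.* The polynomials of degree at most $\ell$ on $\mathfrak g$ form the $\ell$-th symmetric power of the space of affine functions. Symmetrizing in each of the eleven arguments gives a right inverse to the multiplication map $Q_1^{\otimes\ell}\to Q_\ell$. This right inverse is $J$-equivariant and preserves total degree. Composing it with $\sigma_1^{\otimes\ell}$ and with multiplication of sections gives $\sigma_\ell$. ∎

### 6.5. Surjectivity

We have $N_0=\mathbb C$, so let $\ell\ge1$. We show by induction on $d$ that every form $f\in N_\ell$ of degree $d$ lies in $\Psi(A(C)_\ell)$.

Assume $f\neq 0$. By Lemma 6.1, we can write $d=a+b$ with $0\le a,b\le\ell$. Let $\tilde f$ be the symmetric $d$-linear form with $\tilde f(x,\dots,x)=f(x)$. For $j=10,11$, put
$$x_j(Z)=\sum_{i=1}^9\operatorname{tr}(Z_iZ_j)\,v_i\in\mathbb C^3 ,$$
and define
$$P(Z)=\tilde f(\underbrace{x_{10},\dots,x_{10}}_{a},\underbrace{x_{11},\dots,x_{11}}_{b}).$$

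The polynomial $P$ is homogeneous of degree $2d$, and
$$P(u_1e,\dots,u_9e,e',e')=f\Big(\sum u_iv_i\Big).$$
It is $K$-invariant because $x_{10}$ and $x_{11}$ are.

Its degrees in $Z_{10}$ and $Z_{11}$ are $a$ and $b$. Its degree in $Z_i$ for $i\le9$ is at most $\ell$, because $\tilde f$ vanishes whenever $\ell+1$ of its arguments equal $v_i$. Hence $P\in Q_\ell^K$, and $s=\sigma_\ell(P)$ lies in $A(C)_\ell$.

The difference $s^\flat-P$ is conjugation invariant and has total degree less than $2d$. Consider its component of degree $i$ in $(Z_1,\dots,Z_9)$ and degree $j$ in $(Z_{10},Z_{11})$. This component is also conjugation invariant.

Conjugation by $\operatorname{diag}(t,t^{-1},1,\dots,1)$ multiplies its value at $(u_1e,\dots,u_9e,e',e')$ by $t^{2(i-j)}$. So this value is zero unless $i=j$, and in that case $i<d$.

Therefore $\Psi(s)-f$ has degree less than $d$, and is zero if $d=0$. It lies in $N_\ell$ by Lemma 6.2. By induction it lies in the image of $\Psi$, and hence so does $f$.

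Thus $\bigoplus_{\ell\ge0}H^0(\mathrm{Bun}_{\mathrm{SL}_r}(C),\mathcal D^\ell)$ maps onto $N$. By Lemma 6.1, it is not finitely generated. ∎
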